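# KPZ exponents for one-dimensional driven lattice gases with Gibbs invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional lattice gases with finite-range rates, one conserved quantity and an invariant Gibbs measure of finite range. If the flux has non-zero curvature, the variance of the current across the characteristic is of order $t^{2/3}$ and the diffusivity is of order $t^{1/3}$, both up to powers of $\log t$. No product structure, attractiveness, integrability or weak asymmetry is assumed. In particular, the result gives the fluctuation exponents of the Katz–Lebowitz–Spohn model at every interaction strength. The proof compares the lattice gas with a discrete stochastic Hamilton–Jacobi equation whose stationary increments are independent.

**MSC 2020:** 60K35, 82C22, 60H10.

## 1. Introduction

### 1.1. The general problem

Van Beijeren, Kutner and Spohn [4] and Kardar, Parisi and Zhang [11] predicted that fluctuations in a generic one-dimensional driven system with one conservation law spread like $t^{2/3}$, while the integrated current fluctuates like $t^{1/3}$. The prediction allows static correlations, provided they have short range. This paper establishes the two exponents in that setting.

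Let $\Sigma$ be a finite set of spins. Let $\mathsf n:\Sigma\to\mathbb Z$ be a charge whose image is an interval of integers with at least two points. For $\omega\in\Sigma^{\mathbb Z}$ put $\eta_x=\mathsf n(\omega_x)$. We consider the Markov process with generator $L=\sum_xL_x$ under the following assumptions.

**(1.1)** $L_x$ is the translate by $x$ of a Markov generator on $\Sigma^{\{0,\dots,r\}}$ whose transitions preserve $\eta_0+\dots+\eta_r$.

**(1.2)** The Gibbs measure $\nu$ of some translation invariant, real-valued, finite-range interaction is invariant.

**(1.3)** Two configurations that differ at finitely many sites, and carry the same total charge there, can be joined by finitely many transitions, each used forwards or backwards.

The last assumption excludes further conservation laws.

Let $\nu_\theta$ be the Gibbs measure obtained by adding the chemical potential $\theta$, and let $\rho(\theta)=E_\theta\eta_0$. Put $\rho=\rho(0)$ and $\chi=\rho'(0)>0$. The height function satisfies $h_x-h_{x-1}=\eta_x-\rho$, and $h_x(0)-h_x(t)$ is the net charge that has crossed the bond $(x,x+1)$ from left to right. The flux and the characteristic speed are defined by
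$$j(\rho(\theta))=-E_\theta[Lh_0],\qquad V=j'(\rho).$$
For the process started from $\nu$, the two-point function and the diffusivity are
$$S(x,t)=\operatorname{Cov}(\eta_x(t),\eta_0(0)),\qquad D(t)=\frac1{\chi t}\sum_x\big[(x-Vt)^2S(x,t)-x^2S(x,0)\big].$$

Earlier results concern product measures. Ferrari and Spohn [5] found the scaling limit for TASEP, and Balázs and Seppäläinen [3] proved the exponents for ASEP. Balázs, Komjáthy and Seppäläinen [1] treated a class of zero-range processes, and stressed that the product form is critical for their method. Landon, Noack and Sosoe [14] treated a class of interacting diffusions.

Quastel and Valkó [18] obtained $D(t)\asymp t^{1/3}$, in the sense of Laplace transforms, for finite-range exclusion. For general rates with Bernoulli invariant measures they proved bounds of order $t^{1/4}$ and $t^{1/2}$ in the same sense [19], extending [13].

For correlated Gibbs measures, the weakly asymmetric limit was studied by Gonçalves, Jara and Sethuraman [7]. At fixed asymmetry we know of no proof of the exponents, except where a change of coordinates reduces the model to one of the above. The standard example is the model of Katz, Lebowitz and Spohn [12], whose invariant measure is an Ising chain.

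### 1.2. The main result

**Theorem 1.1** (see Theorem 5.3 below). *Assume (1.1)–(1.3) and $j''(\rho)\ne0$. There is $C>0$ such that, for all large $t$,*
$$\frac{t^{2/3}}{(\log t)^C}\le\operatorname{Var}\big(h_{\lfloor Vt\rfloor}(t)-h_0(0)\big)\le t^{2/3}(\log t)^C,\qquad \frac{t^{1/3}}{(\log t)^C}\le D(t)\le t^{1/3}(\log t)^C.$$
*The upper bounds also hold if $j''(\rho)=0$.*

The bounds hold at each time, and not only after a Laplace transform. They identify the exponents, but we do not remove the logarithms. The proof has three ingredients.

*The comparison principle.* Gassiat, Gess, Lions and Souganidis [6, Section 4.1] derive decay rates for stochastic Hamilton–Jacobi equations from the following observation. The mean of the solution is driven by $\int H(u_x)$, while the comparison principle confines it to the range of the initial datum. The accumulated nonlinearity is therefore bounded by an oscillation, and this bound can be fed back into itself.

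We apply their idea to the Green–Kubo formula. The growth rate of the squared correlation length $\ell^2$ is the displacement of the mean height caused by a perturbation of the initial datum. That perturbation is a centered random walk, whose oscillation over a distance $\ell$ is $\sqrt\ell$. A comparison principle thus gives $(\ell^2)'\lesssim\sqrt\ell$, that is, $\ell\lesssim t^{2/3}$.

*Removal of the static correlations.* The lattice gas has neither a comparison principle nor independent increments. Block sums do not cure this, since adjacent blocks of length $m$ have correlation of order $1/m$. Instead we resample the height at the middle of each block, from a law built out of the Perron eigenvectors of the transfer matrix. The increments of the new heights are independent up to errors $\exp(-cm^{1/4})$. Blocks of polylogarithmic length then suffice.

*Comparison of resolvents.* On the new heights, the lattice gas induces a nearest-neighbor drift. Adding a viscosity produces an equation with a comparison principle. We compare the two dynamics in the spirit of Sethuraman [20] and Quastel and Valkó [18], although here they have different state spaces and different invariant measures.

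### 1.3. Organization of the paper

Section 2 treats discrete stochastic Hamilton–Jacobi equations. Section 3 contains two structural lemmas on the lattice gas. Section 4 constructs the coarse-grained heights, and Section 5 proves the main theorem. Open questions are listed in Section 6 and examples in the Appendix.

### 1.4. Notation

The positive constants $c,C$ may change from line to line. We write $\langle f,g\rangle=E[f\bar g]$, $\|f\|^2=\langle f,f\rangle$ and $\hat p(\xi)=\int e^{\mathrm i\xi x}p(x)\,dx$. Sums are oriented, so that $\sum_{a<x\le b}=-\sum_{b<x\le a}$ if $b<a$.

## 2. Fluctuations of discrete stochastic Hamilton–Jacobi equations

Let $\zeta_i=Y_i-Y_{i-1}$ and consider, with independent Brownian motions $B_i$,
$$dY_i=\big[W'(\zeta_{i+1})-W'(\zeta_i)-b(\zeta_i,\zeta_{i+1})\big]dt+\sqrt2\,dB_i,\qquad i\in\mathbb Z.\tag{2.1}$$
Here $\mu=e^{-W}$ is a probability density, and $W'$ and $b=b(y,z)$ are smooth, with bounded derivatives of every positive order. We assume that
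$$\tfrac12\le W''\le2,\qquad|\partial_yb|,\ |\partial_zb|\le\tfrac12,\tag{2.2}$$
and that, for some bounded function $R$,
$$(\partial_y-\partial_z)\big[b(y,z)\mu(y)\mu(z)\big]=(R(y)-R(z))\mu(y)\mu(z).\tag{2.3}$$

With $\partial_i=\partial/\partial Y_i$, the generator is
$$\mathcal L=\sum_i\mathcal L_i,\qquad\mathcal L_i=\partial_i^2+\big[W'(\zeta_{i+1})-W'(\zeta_i)-b(\zeta_i,\zeta_{i+1})\big]\partial_i.$$
Integration by parts gives
$$\int\mathcal L_iG\;\mu(\zeta_i)\mu(\zeta_{i+1})\,dY_i=\int G\,\big(R(\zeta_i)-R(\zeta_{i+1})\big)\mu(\zeta_i)\mu(\zeta_{i+1})\,dY_i.\tag{2.4}$$
The same identity holds for $\mu_\vartheta\propto e^{\vartheta\zeta}\mu$. On a ring the right sides telescope. Hence the product of the $\mu_\vartheta$ is invariant, and time reversal replaces $b$ by $-b$. Both facts pass to $\mathbb Z$, since the drift is Lipschitz and of finite range.

Let $\bar\zeta(\vartheta)$ be the mean of $\mu_\vartheta$, and define the flux by $J(\bar\zeta(\vartheta))=E_\vartheta b$. Taking $G=\zeta_i$ in (2.4), we find
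$$J(\bar\zeta(\vartheta))=-\frac d{d\vartheta}E_\vartheta R.\tag{2.5}$$
Put $\bar\zeta=\bar\zeta(0)$, $v=J'(\bar\zeta)$ and $\kappa=\min(1,|J''(\bar\zeta)|)$. For the stationary process with marginal $\mu$, let
$$s(x,t)=\operatorname{Cov}(\zeta_x(0),\zeta_0(t)),\qquad\mathcal U_q(t)^2=2\sum_x\big(1-\cos q(x+vt)\big)s(x,t).$$

**Theorem 2.1.** *Assume (2.2) and (2.3). There are absolute constants $c,C$ such that, for all $t\ge0$ and $q\in\mathbb R$,*
$$c\kappa^{12}q^2t^{4/3}-Cq^2-Cq^4(1+t)^{8/3}\le\mathcal U_q(t)^2\le Cq^2(1+t)^{4/3}.$$

*Proof.* **Step 1: the comparison principle.** The linearization of (2.1) is
$$\dot\delta_i=a_i^+(\delta_{i+1}-\delta_i)+a_i^-(\delta_{i-1}-\delta_i),\tag{2.6}$$
where $a_i^+=W''(\zeta_{i+1})-\partial_zb$ and $a_i^-=W''(\zeta_i)+\partial_yb$ lie in $[0,5/2]$. Thus, as in [8], $\delta_0(t)$ is the average of $\delta_X(0)$, where $X$ is the endpoint of a walk run backwards from $(0,t)$ with these rates.

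Fix $t$, let $x_0$ be an integer nearest to $-vt$, and set
$$F=Y_0(t)-Y_{x_0}(0),\qquad\ell^4=1+E(X-x_0)^4.$$
In the rest of the proof $\zeta_x$ stands for $\zeta_x(0)$. Varying $\zeta_x$ amounts to taking $\delta(0)=\mathbf 1_{[x,\infty)}$, so
$$\Gamma_x:=\frac{\partial F}{\partial\zeta_x}=P(X\ge x\mid\zeta,B)-\mathbf 1_{\{x_0\ge x\}}.\tag{2.7}$$
The rates are bounded, so $|\Gamma_x|\le C_te^{-|x|}$. This justifies the summations by parts below.

**Step 2: integration by parts.** For Lipschitz $g$, let
$$\tau_g(y)=\mu(y)^{-1}\int_y^\infty(g-Eg)\mu,\qquad\text{so that}\qquad\operatorname{Cov}_\mu(g,H)=E[\tau_gH'].$$
We have $\tau_{W'}=1$, and $\tau_g\ge0$ for non-decreasing $g$. Hence $|\tau_g|\le2\operatorname{Lip}(g)$, and $\gamma=\tau_{\mathrm{id}}$ takes values in $[1/2,2]$. So does $\sigma^2=\operatorname{Var}\zeta_0=E\gamma$.

Let $g_x$ be the translates of a local Lipschitz function of the initial increments. The difference between $F$ and its translate by $-1$ is $\zeta_0(t)-\zeta_{x_0}$. Therefore, for $\varphi$ of polynomial growth,
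$$\sum_x\varphi(x)\operatorname{Cov}(g_x,\zeta_0(t))=\sum_x\varphi(x)\operatorname{Cov}(g_x,\zeta_{x_0})+\sum_x(\varphi(x)-\varphi(x-1))\operatorname{Cov}(g_x,F).\tag{2.8}$$
For $g_x=\zeta_x$, this and (2.7) give
$$\sum_x\varphi(x)s(x,t)=\sigma^2\varphi(x_0)+E\sum_{x_0<x\le X}(\varphi(x)-\varphi(x-1))\gamma(\zeta_x).\tag{2.9}$$
If $\varphi(x)=(x+vt)^p$ with $p$ even, every term of the oriented sum is non-negative. Consequently,
$$\tfrac12E(X+vt)^p\le M_p(t):=\sum_x(x+vt)^ps(x,t)\le2E(X+vt)^p.\tag{2.10}$$

**Step 3: the upper bound on $\ell$.** By time reversal, $\partial_ts(x,t)=\operatorname{Cov}(w_x-w_{x-1},\zeta_0(t))$, where
$$w_x=W'(\zeta_{x+1})-W'(\zeta_x)+b(\zeta_x,\zeta_{x+1})=:J(\bar\zeta)+v(\zeta_x-\bar\zeta)+f_x.$$
Both $|v|$ and the Lipschitz constant of $f_0$ are bounded by absolute constants. The definition of $v$ gives $\operatorname{Cov}(f_0,\zeta_0+\zeta_1)=0$.

With $\varphi(x)=(x+vt)^4$ and $\nabla\varphi(x)=\varphi(x+1)-\varphi(x)$, we have
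$$M_4'=v\sum_x(\varphi'-\nabla\varphi)(x)\,s(x,t)-\sum_x\nabla\varphi(x)\operatorname{Cov}(f_x,\zeta_0(t)).$$
The first sum is $O(\ell^2)$ by (2.9). By (2.8), the second is $O(1)+\sum_x\Delta\varphi(x)\operatorname{Cov}(f_x,F)$, where $\Delta\varphi(x)=12(x+vt)^2+2$.

Integrate $E[f_x\mid\zeta_x]$ by parts in $\zeta_x$, and $f_x-E[f_x\mid\zeta_x]$ by parts in $\zeta_{x+1}$. This yields
$$\operatorname{Cov}(f_x,F)=E[\tau_x\Gamma_x+\tau_x'\Gamma_{x+1}],$$
with $\tau_x$ a bounded function of $\zeta_x$ and $\tau'_x$ a bounded function of $(\zeta_x,\zeta_{x+1})$. Replacing $F$ by $\zeta_x+\zeta_{x+1}$ shows that $E[\tau_x+\tau'_x]=0$. By (2.7),
$$\sum_x\Delta\varphi(x)\operatorname{Cov}(f_x,F)=E\,\mathcal T(X)+O(\ell^2),\qquad\mathcal T(y)=\sum_{x_0<x\le y}\Delta\varphi(x)(\tau_x+\tau'_{x-1}).$$

This is the analogue of the estimate in [6]: the response of the height is bounded by the oscillation of the initial perturbation $\mathcal T$, however $X$ and $\mathcal T$ are correlated.

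The summands of $\mathcal T$ are centered and 1-dependent. Doob's inequality, applied to even and odd $x$ separately, gives
$$\Big\|\max_{|y-x_0|\le n}|\mathcal T(y)|\Big\|_{L^4}\le Cn^{5/2}.$$
Also $P(|X-x_0|>2^k\ell)\le2^{-4k}$. Hölder's inequality on dyadic shells now yields
$$E|\mathcal T(X)|\le C\sum_{k\ge0}(2^k\ell)^{5/2}2^{-3k}\le C\ell^{5/2}.$$
By (2.10), $M_4'\le C(1+M_4)^{5/8}$. Since $M_4(0)=0$,
$$\ell\le C(1+t)^{2/3}.\tag{2.11}$$

**Step 4: the lower bound.** Let
$$\bar F=E[F\mid\zeta],\qquad F_n=E[F\mid\zeta_x,\ |x-x_0|\le n],\qquad N_n=\sum_{|x-x_0|\le n}(\zeta_x-\bar\zeta).$$
By stationarity, $E_\vartheta\bar F=-x_0\bar\zeta(\vartheta)-tJ(\bar\zeta(\vartheta))$. Since $|\Gamma_x|\le C_te^{-|x|}$, the functions $E_\vartheta(F_n-F_{n-1})$ and their first two $\vartheta$-derivatives decay exponentially in $n$, locally uniformly in $\vartheta$. We may therefore differentiate twice at $\vartheta=0$ to get
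$$\lim_{n\to\infty}\operatorname{Cov}(\bar F,N_n^2)=-t\sigma^4J''(\bar\zeta)-(x_0+vt)\bar\zeta''(0)=-t\sigma^4J''(\bar\zeta)+O(1).$$

As $W''\ge1/2$, the product measure satisfies the Poincaré inequality with constant $2$. Together with (2.7), this gives
$$\operatorname{Var}\bar F\le2E|X-x_0|,\qquad\|\bar F-F_n\|^2\le2\sum_{|x-x_0|>n}E|\Gamma_x|\le C\ell^4n^{-3}.$$
The conditional mean of $N_{2n}^2-N_n^2$, given the $\zeta_x$ with $|x-x_0|\le n$, is constant. Hence
$$|\operatorname{Cov}(\bar F,N_{2n}^2-N_n^2)|\le Cn\|\bar F-F_n\|\le C\ell^2n^{-1/2}.$$
Summing over dyadic multiples of $n$, we obtain
$$\frac{\kappa t}4-C-C\ell^2n^{-1/2}\le|\operatorname{Cov}(\bar F,N_n^2)|\le Cn\,(E|X-x_0|)^{1/2}.$$
If $\kappa t$ exceeds a large constant, choose $n=\lceil C'\kappa^{-2}t^{2/3}\rceil$ with $C'$ large. Then (2.11) gives $E|X-x_0|\ge c\kappa^6t^{2/3}$. By (2.10),
$$M_2(t)\ge c\kappa^{12}t^{4/3}-C.\tag{2.12}$$
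When $\kappa t$ is bounded, (2.12) is trivial.

**Step 5: conclusion.** Apply (2.9) to $1-\cos q(x+vt)$, and to its difference with $q^2(x+vt)^2/2$. This gives
$$\mathcal U_q^2\le Cq^2\ell^2,\qquad|\mathcal U_q^2-q^2M_2|\le Cq^4\ell^4.$$
The theorem follows from (2.11) and (2.12). ∎

## 3. Two properties of the lattice gas

Grouping a fixed number of consecutive sites into one spin preserves (1.1)–(1.3). Until the proof of Proposition 5.2 we therefore assume that $L_x$ acts on $(\omega_x,\omega_{x+1})$, and that $\nu$ is a stationary Markov chain whose transition matrix $P$ has positive entries.

We use the standard theory of finite-range particle systems [15]. The adjoint $L^*$ is the finite-range generator with the reversed rates, and local functions form a core for $L$ and $L^*$. Both have the Dirichlet form
$$\mathcal E(f)=\sum_x\mathcal E_x(f),\qquad\mathcal E_x(f)=\tfrac12E\sum_{\omega'}c_x(\omega,\omega')|f(\omega')-f(\omega)|^2,$$
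where $c_x$ are the rates of $L_x$.

The first lemma is the Gibbsian form of the divergence condition of [19].

**Lemma 3.1.** *There is a function $\phi_x=\phi(\omega_{x-1},\omega_x,\omega_{x+1})$ with $E\phi_0=0$ such that, for all real $\theta$ and bounded $g$,*
$$E_\theta[L_xg]=E_\theta[(\phi_x-\phi_{x+1})g]\qquad\text{and}\qquad j(\rho(\theta))=-\frac d{d\theta}E_\theta\phi_0.\tag{3.1}$$

*Proof.* A change of variables gives $E_\theta[L_xg]=E_\theta[u_xg]$, with $u_x$ a function of $\omega_{x-1},\dots,\omega_{x+2}$. Since charge is conserved, $u_x$ does not depend on $\theta$.

Invariance of $\nu$ implies $E[u_0+\dots+u_n\mid\omega_1,\dots,\omega_n]=0$. For $n\ge4$, the Markov property turns this into
$$A(\omega_1,\omega_2,\omega_3)+u_2+\dots+u_{n-2}+\phi_{n-1}=0,$$
with functions $A$ and $\phi$ that do not depend on $n$. Subtracting consecutive identities gives $u_x=\phi_x-\phi_{x+1}$. We may subtract a constant from $\phi$.

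Now take $x=0$ and $g=\sum_{-n<z\le y}\eta_z$, and let $n\to\infty$. We obtain
$$\operatorname{Cov}_\theta(\phi_0,\eta_y)=-j(\rho(\theta))\mathbf 1_{\{y=0\}}.$$
Summation over $y$ gives the second identity. ∎

For an interval $\Lambda$, let $E_\Lambda$ be the conditional expectation given the spins outside $\Lambda$ and the total charge in $\Lambda$. Sharp spectral gaps are known for Kawasaki dynamics [16]. We only need a polynomial bound, which follows from the path method of Jerrum and Sinclair [10].

**Lemma 3.2.** *For every finite interval $\Lambda$ with at least two sites,*
$$\|f-E_\Lambda f\|^2\le C|\Lambda|^C\sum_{\operatorname{dist}(x,\Lambda)\le C}\mathcal E_x(f).$$

*Proof.* Let $n=|\Lambda|$, let $\pi$ be the conditional law, and let $d$ be the diameter of $\mathsf n(\Sigma)$. A *pair change* is a charge-preserving change of two adjacent spins. A *transfer* is a charge-preserving change of at most $2d+2$ spins anywhere in $\Lambda$.

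By (1.3) and compactness, each pair change is realized by boundedly many nearby transitions or reversed transitions. It therefore suffices to bound $\operatorname{Var}_\pi f$ by $Cn^C$ times the Dirichlet form of the pair changes.

A transfer is realized by $O(n)$ pair changes. Bring the relevant spins together by adjacent swaps, modify them one unit of charge at a time, and move them back. Each intermediate word arises from the original by permuting boundedly many subwords and changing boundedly many letters. Its weight is thus comparable to that of the original, which it determines up to $Cn^C$ possibilities. So it suffices to bound $\operatorname{Var}_\pi f$ by $Cn^C$ times the Dirichlet form of the transfers.

Given $\omega,\omega'$, regard the piecewise linear primitive of $\eta'-\eta$ as a function on a circle of length $n$. By the mountain climbing lemma [21], two points can move continuously from a maximum to a minimum, one along each of the two arcs, while staying at equal heights. On a flat piece, one waits for the other.

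Round the two positions to integers and erase loops. This gives arcs $I_0=\emptyset,\dots,I_p=\Lambda$ with $p\le(n+1)^2$, such that consecutive arcs differ in at most two sites and $|\sum_{I_k}(\eta'_x-\eta_x)|\le d$.

Exchange $\omega$ and $\omega'$ on $I_k$, and restore the total charge of each configuration by changing at most $d$ spins. Call the results $\omega^k$ and $\tilde\omega^k$. Then $(\omega^k)$ is a path of transfers from $\omega$ to $\omega'$, and
$$\pi(\omega)\pi(\omega')\le C\pi(\omega^k)\pi(\tilde\omega^k).$$
Moreover, $(\omega^k,\tilde\omega^k)$ determines $(\omega,\omega')$ up to $Cn^C$ possibilities. Apply the Cauchy–Schwarz inequality along the path and sum over $\tilde\omega^k$. ∎

## 4. Coarse-graining to independent increments

Let $T$ be large, and set
$$m=\lceil(\log T)^5\rceil,\qquad K=2m+2,\qquad\varsigma=\sqrt{\chi K},\qquad M=m^{1/8}.$$
Constants do not depend on $T$. A quantity is *negligible*, and is denoted by $\varepsilon$, if it is $O(T^{-A})$ for every $A$. For example, $e^{-cM^2}$ is negligible.

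### 4.1. Nearly Gaussian densities

Let $P_\theta(a,a')=P(a,a')e^{\theta(\mathsf n(a')-\rho)}$. We recall the standard spectral facts; see [9]. For complex $\theta$ near $0$,
$$P_\theta^n(a,a')=e^{n\psi(\theta)}\mathsf r_\theta(a)\mathsf l_\theta(a')+O(e^{-cn}),\qquad\psi(\theta)=\tfrac12\chi\theta^2+O(\theta^3).\tag{4.1}$$
The functions $\psi,\mathsf r,\mathsf l$ are analytic, and real for real $\theta$. They satisfy $\psi'(\theta)=\rho(\theta)-\rho$, $\mathsf r_0=1$, $\mathsf l_0>0$ and $\sum_a\mathsf l_\theta(a)\mathsf r_\theta(a)=1$. Three consecutive spins have, under $\nu_\theta$, the law
$$e^{-2\psi(\theta)}\mathsf l_\theta(a)P_\theta(a,a')P_\theta(a',a'')\mathsf r_\theta(a'').\tag{4.2}$$
Finally, $P$ is positive and $\mathsf n(\Sigma)$ contains two consecutive integers, so
$$|P^n_{\mathrm i\xi}(a,a')|\le Ce^{-cn\xi^2}\qquad\text{for }|\xi|\le\pi.\tag{4.3}$$

The factors in (4.1) need not be Laplace transforms of positive measures. The next lemma shows that this fails only by a negligible amount.

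**Lemma 4.1.** *Let $A$ be analytic near $0$ and real on the real axis. For $n\in\{m,K\}$, let $\Phi(z)=A(z/\varsigma)e^{n\psi(z/\varsigma)}$, and let $\mathsf g$ be the centered Gaussian density of variance $s^2=n/K$. There are $\mathsf e\in C_c^\infty(\mathbb R)$, with $\|\mathsf e\|_{C^k}\le C_km^{-1/8}$ for all $k$, and a Schwartz function $p_0$, such that $p=(A(0)+\mathsf e)\mathsf g$ satisfies*
$$|p(x)-p_0(x)|\le\varepsilon e^{-cx^2},\qquad|\hat p_0(\xi)-\Phi(\mathrm i\xi)\mathbf 1_{\{|\xi|\le M\}}|\le\varepsilon e^{-c\xi^2}.$$
*Moreover, $\int x^kp_0\,dx=\Phi^{(k)}(0)$ for $k\le3$.*

We say that $p$ *represents* $Ae^{n\psi}$.

*Proof.* Write $\Phi(z/s)e^{-z^2/2}=\sum_kc_kz^k$. On $|z|\le6M$ this function equals $A(0)+O(M^3/\sqrt m)$. Hence $|c_k|\le Cm^{-1/8}(6M)^{-k}$ for $k\ge1$.

Let $\mathrm{He}_k(y)=E(y+\mathrm i\mathcal N)^k$, with $\mathcal N$ standard normal, be the Hermite polynomials. Set
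$$p_0(x)=\mathsf g(x)\sum_{k\le M^2}c_k\mathrm{He}_k(x/s),\qquad\text{so that}\qquad\int e^{zx}p_0\,dx=e^{s^2z^2/2}\sum_{k\le M^2}c_k(sz)^k.$$
Let $\mathsf e$ be the sum over $1\le k\le M^2$, multiplied by a smooth cutoff equal to $1$ for $|x/s|\le M$ and to $0$ for $|x/s|\ge2M$.

For $k\le M^2$ we have $|\mathrm{He}_k(y)|\le(|y|+M)^k$. Together with $\mathrm{He}_k'=k\,\mathrm{He}_{k-1}$, this gives the bounds on $\mathsf e$. The inequality
$$\sum_{k\le M^2}\Big(\frac{|y|+M}{6M}\Big)^k\le2e^{y^2/8}$$
controls $p-p_0$ for $|x/s|\ge M$, and $\hat p_0$ for $|\xi|>M$. For $|\xi|\le M$, the omitted Taylor terms sum to $O(6^{-M^2})$. ∎

Using the lemma, choose

- $\alpha_a$ representing $\mathsf r_\theta(a)e^{m\psi}$, and $\beta_a$ representing $\mathsf l_\theta(a)e^{m\psi}$;
- $\mu$ representing $e^{K\psi}$, and $R\mu$ representing $(E_\theta\phi_0)e^{K\psi}$.

The functions $\alpha_a,\beta_a,\mu$ are positive and comparable to Gaussians. We normalize $\mu$ to have mass one, which is a negligible change. Put $W=-\log\mu$ and
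$$b(y,z)=\frac1{\mu(y)\mu(z)}\int_0^\infty\big(R(y-u)-R(z+u)\big)\mu(y-u)\mu(z+u)\,du.\tag{4.4}$$

**Lemma 4.2.** *For large $T$, the pair $(W,b)$ satisfies the assumptions of Section 2, with derivative bounds uniform in $T$. Moreover,*
$$|\bar\zeta|\le\varepsilon,\qquad|v-V/K|\le\varepsilon,\qquad|J''(\bar\zeta)-\varsigma K^{-2}j''(\rho)|\le\varepsilon.$$

*Proof.* We have $W''=1+O(m^{-1/8})$, and $\|R\|_{C^k}\le C_km^{-1/8}$ because $E\phi_0=0$. Differentiating (4.4) gives (2.3).

By antisymmetry, the integrand in (4.4) has zero integral over $u\in\mathbb R$. It follows that $b$ is symmetric, so we may assume $y\le z$. The Gaussian factors then contribute $e^{-u(z-y)-u^2}\le e^{-u^2}$, and their derivatives only produce powers of $u$. Thus $\|b\|_{C^k}\le C_km^{-1/8}$, and (2.2) holds.

Put $\theta=\vartheta/\varsigma$. By Lemma 4.1, the derivatives at $0$, up to order three, of $\log\int e^{\vartheta\zeta}\mu$ and of $E_\vartheta R$ differ negligibly from those of $K\psi(\theta)$ and of $E_\theta\phi_0$. Compare (2.5) with (3.1). To second order and up to negligible errors, $J(y)$ agrees with $\varsigma^{-1}j(\rho+\varsigma y/K)$. ∎

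### 4.2. The coarse-grained heights

Consider the segments $[x_i^-,x_i^+]$, where $x_i^\pm=iK\pm m$. The single site $z_i=x_i^--1$ separates segments $i-1$ and $i$. Write
$$a_i^\pm=\omega_{x_i^\pm},\qquad H_i^\pm=h_{x_i^\pm}/\varsigma.$$
Given $\omega\sim\nu$, sample the $Y_i$ independently with densities
$$q_i(y)=\frac{\alpha_{a_i^-}(y-H_i^-)\,\beta_{a_i^+}(H_i^+-y)}{(\alpha_{a_i^-}*\beta_{a_i^+})(H_i^+-H_i^-)}.\tag{4.5}$$
Let $\mathbb P$ be the joint law, and put $\zeta_i=Y_i-Y_{i-1}$. Uniformly in $\omega$, the density $q_i$ is comparable to the Gaussian with mean $\bar H_i=(H_i^-+H_i^+)/2$ and variance $m/(2K)$. Also $|(\log q_i)'(y)|\le C(1+|y-\bar H_i|)$.

Let $\Lambda_i=\{x:x_{i-1}^-<x<x_{i+1}^+\}$. Let $\mathcal Z_i$ consist of the spins and heights outside $\Lambda_i$ and of the $Y_{i'}$ with $i'\ne i$. Here all heights are measured from the height at $x_{i-1}^-$.

**Proposition 4.3.** *(i) For $n\le T^C$, the law of $(\zeta_i)_{|i|\le n}$ under $\mathbb P$ is within total variation distance $\varepsilon$ of the product of copies of $\mu$.*

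*(ii) There is a positive measure $\mathfrak m$ such that the images under $(\mathcal Z_i,Y_i)$ of $\mathbb P$ and of $(\phi_{z_i}-\phi_{z_{i+1}})\mathbb P$ are within total variation distance $\varepsilon$ of, respectively,*
$$\mu(\zeta_i)\mu(\zeta_{i+1})\,dY_i\,\mathfrak m(d\mathcal Z_i)\qquad\text{and}\qquad\big(R(\zeta_i)-R(\zeta_{i+1})\big)\mu(\zeta_i)\mu(\zeta_{i+1})\,dY_i\,\mathfrak m(d\mathcal Z_i).$$
*Under all these measures, each moment of each $\zeta_{i'}$ is bounded by a power of $m$.*

*Proof.* **The transition across a segment.** Let $p(a,a',u)$ be the probability that $a_i^+=a'$ and $H_i^+-H_i^-=u$, given $a_i^-=a$. The variable $u$ runs over a translate of $\varsigma^{-1}\mathbb Z$. By Fourier inversion, (4.1), (4.3) and Lemma 4.1, both $\varsigma p(a,a',u)$ and $\alpha_a*\beta_{a'}(u)$ equal
$$\frac1{2\pi}\int_{-M}^Me^{-\mathrm i\xi u}\big[\mathsf r_\theta(a)\mathsf l_\theta(a')e^{2m\psi(\theta)}\big]_{\theta=\mathrm i\xi/\varsigma}\,d\xi+O(\varepsilon).$$
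The first vanishes for $|u|>C\sqrt m$, and the second is $O(e^{-cu^2})$. Hence
$$\sum_{a',u}|p(a,a',u)-\varsigma^{-1}\alpha_a*\beta_{a'}(u)|\le\varepsilon.$$
At a negligible cost in total variation, we may therefore replace the transition kernel from $(a_i^-,H_i^-)$ to $(Y_i,a_i^+,H_i^+)$ by
$$\alpha_{a_i^-}(Y_i-H_i^-)\cdot\varsigma^{-1}\beta_{a_i^+}(H_i^+-Y_i).\tag{4.6}$$
This kernel factorizes at $Y_i$.

**The transition between segments.** Make this replacement on segments $i-1$ and $i$. Insert a function $g$ of the three spins centered at $z_i$, and sum out the variables between $Y_{i-1}=y$ and $Y_i=y'$. The result is
$$Q_g(y,y')=\frac1\varsigma\sum_{u,a,a',a''}\beta_a(u-y)\,P(a,a')P(a',a'')\,g(a,a',a'')\,\alpha_{a''}\Big(y'-u-\frac{\mathsf n(a')+\mathsf n(a'')-2\rho}\varsigma\Big),$$
where $u$ again runs over a translate of $\varsigma^{-1}\mathbb Z$.

Replace $\alpha$ and $\beta$ by their Schwartz approximations from Lemma 4.1. The summand, as a function of $u$, then has Fourier transform $O(e^{-c\xi^2})$. By Poisson summation, $\varsigma^{-1}\sum_u$ may be replaced by $\int du$ with negligible error.

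We are left with a convolution in $y'-y$. Up to $\varepsilon e^{-c\xi^2}$, its Fourier transform is $\mathbf 1_{\{|\xi|\le M\}}$ times
$$e^{2m\psi(\theta)}\sum_{a,a',a''}\mathsf l_\theta(a)P_\theta(a,a')P_\theta(a',a'')\,g(a,a',a'')\,\mathsf r_\theta(a'')=e^{K\psi(\theta)}E_\theta g,\qquad\theta=\mathrm i\xi/\varsigma.$$
The equality is (4.2), continued analytically. All the functions involved are also $O(e^{-c(y'-y)^2})$, so
$$|Q_1(y,y')-\mu(y'-y)|+|Q_\phi(y,y')-(R\mu)(y'-y)|\le\varepsilon e^{-c(y'-y)^2}.\tag{4.7}$$
Poisson summation gives in the same way $\varsigma^{-1}\sum_{a,u}\beta_a(u-y)=1+O(\varepsilon)$.

**Conclusion.** For (i), use (4.6) on the $2n+2$ segments involved, sum out all spins and heights, and apply (4.7) to each of the factors $Q_1$.

For (ii), use (4.6) on segments $i-1$, $i$ and $i+1$, and sum out the spins and heights in $\Lambda_i$. The factors depending on $Y_i$ are $Q_1Q_1$ for the first measure, and $Q_\phi Q_1-Q_1Q_\phi$ for the second. The remaining factors are the same in both cases and define $\mathfrak m$. Now apply (4.7). The moment bounds follow from the Gaussian bounds on $\alpha$, $\beta$, $\mu$ and $q_i$. ∎

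## 5. Comparison of the two dynamics

Write $\|\nabla G\|^2=\sum_i\|\partial_iG\|^2$. We call a smooth function $G$ of $(\zeta_i)$ *admissible* if, for a constant $C$ independent of $T$,
$$|G(0)|\le T^C,\qquad\Big|\frac{\partial G}{\partial\zeta_i}\Big|\le T^Ce^{-|i|/T^C},\qquad\Big|\frac{\partial^2G}{\partial\zeta_i\partial\zeta_{i'}}\Big|\le T^Ce^{-(|i|+|i'|)/T^C}.\tag{5.1}$$
Such a function and its gradient depend negligibly on the variables outside a window of polynomial length, and their moments are polynomial in $T$. By the Cauchy–Schwarz inequality, Proposition 4.3 may therefore be used, with negligible error, in integrals that involve them. In particular, inner products of admissible functions, and of their gradients, are the same under $\mathbb P$ and under $\mu^{\otimes\mathbb Z}$ up to $\varepsilon$.

**Proposition 5.1.** *Let $G$ be admissible, let $g=E[G\mid\omega]$, and let $f=f(\omega)$ satisfy $|f|\le T^C$. Then, under $\mathbb P$,*
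$$|\langle Lg-\mathcal LG,f\rangle|\le m^C\mathcal E(f)^{1/2}\|\nabla G\|+\varepsilon.$$

*Proof.* By (5.1), the single-site oscillations of $g$ are summable, so $g$ lies in the domain of $L$. Put
$$L^{(i)}=\sum_{z_i\le x<z_{i+1}}L_x,\qquad f_i=E_{\Lambda_i}f.$$
We estimate $\sum_i\langle L^{(i)}g-\mathcal L_iG,f\rangle$. Outside a window of polynomial length, the sum is negligible. Inside it, we split $f=(f-f_i)+f_i$.

**The term $f-f_i$.** A transition $\omega\to\omega'$ of $L^{(i)}$ changes none of the densities (4.5) other than $q_i$, and only four bonds can change $q_i$. The center $\bar H_i$ moves by $O(1/\varsigma)$. By the Gaussian bounds, the distribution functions of $Y_i$ before and after the transition differ at $y$ by at most $Ce^{|y-\bar H_i|}q_i(y)$. Integration by parts gives
$$|g(\omega')-g(\omega)|^2\le CE\big[|\partial_iG|^2\mid\omega\big],\qquad\text{whence}\qquad\|L^{(i)}g\|\le C\|\partial_iG\|.$$

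Next, $f-f_i$ does not depend on $Y_i$. Integrating by parts conditionally on $\omega$, we get
$$\langle\mathcal L_iG,f-f_i\rangle=\big\langle\big[W'(\zeta_{i+1})-W'(\zeta_i)-b(\zeta_i,\zeta_{i+1})-(\log q_i)'(Y_i)\big]\partial_iG,\ f-f_i\big\rangle.$$
The bracket is at most $Cm$, except on an event whose contribution is negligible by the Gaussian tails.

The intervals $\Lambda_i$ have bounded overlap, so Lemma 3.2 gives $\sum_i\|f-f_i\|^2\le m^C\mathcal E(f)$. These terms therefore satisfy the stated bound.

**The term $f_i$.** The transitions of $L^{(i)}$ leave $f_i$ unchanged. By Lemma 3.1,
$$\langle L^{(i)}g,f_i\rangle=E\big[L^{(i)}(g\bar f_i)\big]=E\big[(\phi_{z_i}-\phi_{z_{i+1}})G\bar f_i\big].$$
Since $f_i$ is a function of $\mathcal Z_i$, Proposition 4.3(ii) shows that $\langle L^{(i)}g-\mathcal L_iG,f_i\rangle$ differs negligibly from
$$\int\bar f_i\int\Big[\big(R(\zeta_i)-R(\zeta_{i+1})\big)G-\mathcal L_iG\Big]\mu(\zeta_i)\mu(\zeta_{i+1})\,dY_i\,\mathfrak m(d\mathcal Z_i).$$
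The inner integral vanishes by (2.4). ∎

For $k\in\mathbb R$, let $\xi=N^{-1/2}\sum_{x=1}^Ne^{\mathrm ikx}(\eta_x-\rho)$, and define
$$U_k(t)=\lim_{N\to\infty}\big\|e^{-\mathrm ikVt}\xi(\omega(t))-\xi(\omega(0))\big\|.$$
Exponential mixing of $\nu$ and finite speed of propagation give $|S(x,t)|\le C\min(1,e^{Ct-c|x|})$. Conservation of charge gives $\sum_xS(x,t)=\chi$. Hence the squared norm converges, with error $O((1+t)^2/N)$, to
$$U_k(t)^2=2\sum_x\big(1-\cos k(x-Vt)\big)S(x,t)-2\sum_x(1-\cos kx)S(x,0).\tag{5.2}$$
Stationarity and the triangle inequality imply
$$U_k(t)\le C,\qquad|U_k(t+s)-U_k(t)|\le U_k(s)\le U_k(t+s)+U_k(t).\tag{5.3}$$
Taylor expansion of (5.2) gives
$$|k^{-2}U_k(t)^2-\chi tD(t)|\le Ck^2(1+t)^5.\tag{5.4}$$
Finally, set
$$\Theta_k(T)=\frac1T\int_0^\infty e^{-t/T}U_k(t)^2\,dt.$$

**Proposition 5.2.** *Assume (1.1)–(1.3). For large $T$ and all $k$,*
$$\Theta_k(T)\le k^2T^{4/3}(\log T)^C.$$
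*If $j''(\rho)\ne0$ and $|k|\le T^{-2/3}(\log T)^{-C}$, then also $\Theta_k(T)\ge k^2T^{4/3}(\log T)^{-C}$.*

*Proof.* **Reductions.** Suppose that sites are grouped $r$ at a time, and let $\tilde U$ refer to the grouped system. Freezing the phase $e^{\mathrm ikx}$ on each group shows that $|U_k-r^{-1/2}\tilde U_{kr}|\le C|k|$. We may therefore work in the setting of Section 3.

The case $|k|>1$ follows from (5.3). By (5.4), $k^{-2}\Theta_k(T)$ varies by $O(1/T)$ on $0<|k|\le T^{-3}$. So we assume $T^{-3}\le|k|\le1$.

**The two Fourier modes.** Let $n=\lceil T^{20}\rceil$, $N=nK$, and
$$\Xi=\varsigma N^{-1/2}\sum_{i=1}^ne^{\mathrm ikKi}\zeta_i.$$
With $Z_i=\varsigma Y_i-h_{iK}$, we have $\varsigma\zeta_i=h_{iK}-h_{(i-1)K}+Z_i-Z_{i-1}$. The sequence $(Z_i)$ is stationary, and $|\operatorname{Cov}(Z_0,Z_i)|\le Cm^2e^{-c|i|}$. Freezing the phase on each block and summing the $Z_i$ by parts, we obtain
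$$\delta:=\|\xi-\Xi\|\le m^C(|k|+N^{-1/2})\le m^C|k|.$$

**The two resolvents.** Put $\lambda=1/T$, and solve
$$(\lambda-\mathrm ikV-L^*)f=\lambda\xi,\qquad(\lambda+\mathrm ikV-\mathcal L)G=\lambda\Xi.\tag{5.5}$$
Then $|f|\le C\sqrt N$.

We check that $G$ is admissible. For the solution of (2.1), consider the first and second derivatives of $\zeta_{i_0}(t)$ with respect to the initial increments. They are $O(1+t)$, by the maximum principle for (2.6) and Duhamel's formula. By Gronwall's lemma they are also $O(e^{Ct-|i-i_0|})$, for each variable $\zeta_i$ in which we differentiate. Integrating these bounds against $\lambda e^{-\lambda t}dt$ gives the derivative bounds in (5.1). The bound on $G(0)$ then follows, because the resolvent is a contraction in $L^2(\mu^{\otimes\mathbb Z})$.

Testing (5.5) with $f$ and with $G$ gives
$$\begin{aligned}\mathsf A&:=\operatorname{Re}\langle\xi,\xi-f\rangle=\|\xi-f\|^2+T\mathcal E(f),\\ \mathsf B&:=\operatorname{Re}\langle\Xi-G,\Xi\rangle=\|\Xi-G\|^2+T\|\nabla G\|^2.\end{aligned}\tag{5.6}$$
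The second line is computed under $\mu^{\otimes\mathbb Z}$, and each of its terms changes negligibly under $\mathbb P$. Writing the resolvents as time integrals and using Lemma 4.2, we also have
$$2\mathsf A=\Theta_k(T)+O(T^{-10}),\qquad2\mathsf B=\frac\chi T\int_0^\infty e^{-t/T}\mathcal U_{kK}(t)^2\,dt+O(T^{-10}).\tag{5.7}$$

**The comparison.** Let $g=E[G\mid\omega]$. Since $f$ and $\xi$ depend only on $\omega$, (5.5) implies
$$T\langle Lg-\mathcal LG,f\rangle=\langle\Xi,f\rangle-\langle G,\xi\rangle=\langle\Xi-G,\xi\rangle-\langle\Xi,\xi-f\rangle.$$
Take real parts, and use (5.6) and Proposition 5.1. We find
$$|\mathsf A-\mathsf B|\le m^C\sqrt{\mathsf A\mathsf B}+\delta\big(\sqrt{\mathsf A}+\sqrt{\mathsf B}\big)+\varepsilon.$$
Hence
$$\mathsf A\le m^C(\mathsf B+k^2),\qquad\mathsf B\le m^C(\mathsf A+k^2).$$

By (5.7) and Theorem 2.1, $\mathsf B\le m^Ck^2T^{4/3}$. If $j''(\rho)\ne0$, then $\kappa\ge cm^{-3/2}$ by Lemma 4.2, and Theorem 2.1 gives
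$$\mathsf B\ge m^{-C}k^2T^{4/3}-m^Ck^2-m^Ck^4T^{8/3}.$$
Since $m=\lceil(\log T)^5\rceil$, both claims follow. ∎

It remains to remove the Laplace transform. An upper bound of this kind appears in [18]. The inequalities (5.3) give the lower bound as well.

**Theorem 5.3.** *Assume (1.1)–(1.3). There is $C>0$ such that, for all large $t$ and all $k\ne0$, the three quantities*
$$\frac{U_k(t)^2}{k^2t^{4/3}},\qquad\frac{D(t)}{t^{1/3}},\qquad\frac{\operatorname{Var}(h_{\lfloor Vt\rfloor}(t)-h_0(0))}{t^{2/3}}$$
*are at most $(\log t)^C$. If $j''(\rho)\ne0$, they are at least $(\log t)^{-C}$, provided for the first one that $|k|\le t^{-2/3}(\log t)^{-C}$.*

*Proof.* **The bounds on $U_k$.** By (5.3), $U_k(t)\le U_k(s)+U_k(t-s)$. Squaring and averaging over $s\in[0,t]$ gives $U_k(t)^2\le4e\,\Theta_k(t)$. Using Proposition 5.2 and (5.3) once more, we get
$$\sup_{s\le t}U_k(s)^2\le k^2t^{4/3}(\log t)^{C_1}.\tag{5.8}$$

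For every $s\ge0$ we also have $U_k(s)\le(s/t)U_k(t)+\sup_{s'\le t}U_k(s')$. Therefore, for $A\ge1$,
$$\Theta_k(At)\le4A^2U_k(t)^2+2k^2t^{4/3}(\log t)^{C_1}.$$
Assume $j''(\rho)\ne0$, and take $A=(\log t)^{C_2}$. For $k$ in the range of Proposition 5.2 with $T=At$, the left side is at least $A^{4/3}k^2t^{4/3}(\log(At))^{-C}$. If $C_2$ is large, half of this absorbs the last term. This proves the lower bound on $U_k(t)$.

**The diffusivity.** Let $k\to0$ and use (5.4).

**The current.** Fix $z\in\mathbb Z$ and put $F_x=h_{x+z}(t)-h_x(0)$. Then
$$F_n-F_0=\sum_{x=1}^n\big(\eta_{x+z}(t)-\eta_x(0)\big),$$
so that
$$\operatorname{Var}(F_n-F_0)=2\sum_x\min(n,|x-z|)S(x,t)-2\sum_x\min(n,|x|)S(x,0).$$
The sequence $(F_x)$ is a square integrable, translation covariant function of the initial configuration and of the Poisson clocks, which together are mixing in space. Thus $\operatorname{Cov}(F_n,F_0)\to0$, and
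$$\operatorname{Var}\big(h_z(t)-h_0(0)\big)=\sum_x|x-z|S(x,t)-\sum_x|x|S(x,0).\tag{5.9}$$
For product measures this identity is due to [2].

The right side of (5.9) is affine in $z$ between consecutive integers, and the standard deviations at consecutive integers differ by $O(1)$. It therefore suffices to estimate the right side at $z=Vt$. By (5.2) and $\int_{\mathbb R}k^{-2}(1-\cos ky)\,dk=\pi|y|$, its value there is
$$\frac1{2\pi}\int_{\mathbb R}\frac{U_k(t)^2}{k^2}\,dk.$$
For the upper bound, use (5.8) on $|k|\le t^{-2/3}$ and $U_k\le C$ elsewhere. For the lower bound, keep only $|k|\le t^{-2/3}(\log t)^{-C}$. ∎

## 6. Open questions

The logarithms come from the block length $m$, which must grow with $T$ for the errors in Proposition 4.3 to be negligible. We expect the bounds to hold with constants, and the rescaled current to converge to the Baik–Rains law. Neither statement is proved here.

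The argument uses an invariant Gibbs measure, so it says nothing about rates whose invariant measures are unknown. With several conservation laws, (2.1) would become a system, for which no comparison principle is available.

## Appendix. Examples

### A.1. The Katz–Lebowitz–Spohn model

Let $\Sigma=\{0,1\}$ and $|\epsilon|,|\delta|<1$. Particles jump to the right according to
$$0100\xrightarrow{1+\delta}0010,\qquad1100\xrightarrow{1+\epsilon}1010,\qquad0101\xrightarrow{1-\epsilon}0011,\qquad1101\xrightarrow{1-\delta}1011.$$
The Ising measures giving weight $(1-\epsilon)/(1+\epsilon)$ to each pair of adjacent particles are invariant [12]. They are not product measures unless $\epsilon=0$. Every nearest-neighbor exchange is a transition or the reverse of one, so (1.3) holds.

The flux is analytic and positive on $(0,1)$, and tends to $0$ at both ends. Thus $j''$ has only isolated zeros. Both bounds of Theorem 1.1 hold at every other density, for all $\epsilon$ and $\delta$.

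### A.2. General interactions and internal states

Nagahata [17] constructed, for every finite-range Gibbs measure on $\{0,1\}^{\mathbb Z}$, reversible exchange rates of gradient type. Biasing such rates preserves the Gibbs measure [12]. This gives driven dynamics satisfying (1.1) and (1.2) for every finite-range interaction.

The charge $\mathsf n$ need not be injective. The theorem therefore also covers particles with finitely many internal states, and lattice gases on strips of fixed width, whenever (1.2) and (1.3) hold.
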